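\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Exceptional Dehn Fillings of Congruence Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Up to finitely many exceptions, we determine which cusped congruence $3$-manifolds have a non-hyperbolic Dehn filling: those containing an embedded totally geodesic punctured sphere, projective plane, torus or Klein bottle. We also show that the Heegaard genus of every filling grows linearly with the volume, and that filling asymptotically preserves volume.
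\end{abstract}

\maketitle

\section{Introduction}

Throughout, $d$ is a square-free positive integer, $k=\Q(\sqrt{-d})$, and $O_d$ is the ring of integers of $k$. For a non-zero ideal $I\subset O_d$ we write $\Gamma(I)<\PSL(2,O_d)$ for the principal congruence group of level $I$. By a {\em congruence manifold} we mean a manifold $M=\H^3/\Gamma$, where $\Gamma$ is a torsion-free Kleinian group containing some $\Gamma(I)$. Both $d$ and $I$ may vary, and $\Gamma$ need not lie in $\PSL(2,O_d)$. A {\em Dehn filling} of $M$ is obtained by filling some or all of its cusps, and is {\em exceptional} if it is not hyperbolic.

Baker, Goerner and Reid \cite{BGR} found all pairs $(d,I)$ for which $\H^3/\Gamma(I)$ is a link complement in $S^3$. The question came from Thurston, whose stated reason for asking was that some of the known examples have very many exceptional fillings for their volume. Principal congruence manifolds of large level have no exceptional fillings, by the $6$-Theorem \cite{Ag,La1}. For general congruence manifolds this is false, and our main result says when it fails. Let $Y_1(q)=\H^2/\Gamma_1(q)$ denote the usual modular curve.

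\begin{theorem}\label{main}
For all but finitely many congruence manifolds $M$, the following are equivalent:
\begin{enumerate}
\item $M$ has an exceptional Dehn filling.
\item $M$ contains an embedded totally geodesic surface which is a punctured sphere, projective plane, torus or Klein bottle.
\end{enumerate}
Every surface as in {\rm (2)} is covered by $Y_1(q)$ for some $4\le q\le 39$. In any exceptional filling, one of these surfaces acquires non-negative Euler characteristic when its meridional punctures are capped off. Infinitely many congruence manifolds satisfy {\rm (1)} and {\rm (2)}.
\end{theorem}

Thus exceptional fillings in dimension three are governed by the modular curves of genus zero and one. That there are finitely many such curves was proved by Dennin \cite{De}, settling a conjecture of Rademacher. Zograf \cite{Zo} showed that the genus of a congruence modular curve in fact grows linearly with its area. Our second result is the $3$-dimensional form of Zograf's theorem. We write $g(N)$ for the Heegaard genus of $N$, $\|N\|$ for its simplicial volume, and $v_3$ for the volume of the regular ideal tetrahedron.

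\begin{theorem}\label{genus}
There is $c>0$ such that, for every $\epsilon>0$, all but finitely many congruence manifolds $M$ have the following property. If $M$ embeds in a closed orientable $3$-manifold $N$, then
$$g(N)\ge c\,\vol(M)\qquad\text{and}\qquad v_3\|N\|\ge(1-\epsilon)\vol(M).$$
\end{theorem}

The first bound has the right order and the second is sharp: a Dehn filling $N$ of any $M$ satisfies $g(N)\le C\vol(M)$ for a universal $C$ \cite{KR}, and $v_3\|N\|\le\vol(M)$ \cite[\S6.5]{Th}.

\begin{corollary}\label{cor}
Fix $g\ge0$.
\begin{enumerate}
\item Only finitely many congruence manifolds embed in closed orientable $3$-manifolds of Heegaard genus at most $g$.
\item A closed orientable hyperbolic $3$-manifold of Heegaard genus at most $g$ and sufficiently large volume contains no link whose complement is a congruence manifold. Neither does the product of a circle with a closed orientable surface of sufficiently large genus.
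\end{enumerate}
\end{corollary}

The case $g=0$ of (1) is the question raised in \cite{BR}. In contrast to (2), every closed orientable $3$-manifold contains an arithmetic link, since the figure-eight knot is universal \cite{HLM}.

As we explain in \S\ref{prelim}, the arithmetic input to both theorems is the following statement. If $u,v$ are parabolic, lift them to matrices of trace $2$ and put $q(u,v)=\tr(uv)-2$. For a parabolic fixed point $\xi$ of $\Gamma$, let $u_\xi\in\Gamma$ be a shortest translation fixing $\xi$, and let $B_\xi$ be the closed horoball on whose boundary $u_\xi$ has Euclidean length $1$. For a plane $\Pi\subset\H^3$, put $\Pi^0=\Pi\setminus\bigcup_\xi\operatorname{int}B_\xi$.

\begin{theorem}\label{main2}
Fix $Q,R>0$. For all but finitely many congruence manifolds $\H^3/\Gamma$, the following holds whenever $u,v\in\Gamma$ are parabolic and $q=q(u,v)$ satisfies $0<|q|\le Q$.
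\begin{enumerate}
\item $q\in\Z$ and $|q|\ge4$. The group $\langle u,v\rangle$ preserves a plane $\Pi$, whose stabilizer in $\Gamma$ contains a conjugate of $\Gamma_1(|q|)$.
\item Every element of $\Gamma$ which moves a point of $\Pi^0$ by at most $R$ preserves $\Pi$.
\end{enumerate}
\end{theorem}

Some comments on methods and limitations are in order. The area estimate in \S\ref{exceptional} adapts Agol's proof of the $6$-Theorem \cite{Ag}. The cone construction in \S\ref{cone} descends from the Gromov--Thurston $2\pi$-Theorem, through Mosher--Sageev \cite{MS} and Fujiwara--Manning \cite{FM}, who cone off cusps. Here we must cone off unions of cusps and modular curves. Straightening is due to Gromov and Thurston (see also \cite{IY}). Bounding Heegaard genus by sweepouts and a Cheeger constant follows Lackenby \cite{La2} and Bachman--Cooper--White \cite{BCW}; the point here is to use the Cheeger constant of $M$, as nothing is assumed about $N$. We do not determine the finite sets of exceptions, so the list in \cite{BGR} is not extended. No computer calculation is used.

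\section{Preliminaries and techniques}\label{prelim}

There are finitely many arithmetic manifolds of bounded volume \cite{Bo}, so ``for all but finitely many $M$'' means ``for $\vol(M)$ large''. A constant is {\em absolute} if it depends on none of our choices.

The group $\Gamma$ lies in $\PGL(2,k)$, and $\tr^2\gamma\in O_d$ for all $\gamma\in\Gamma$ (see \cite{MR}). Only finitely many imaginary quadratic integers have absolute value below a given bound. Hence there is an absolute $\epsilon_0\in(0,1/2)$ such that every non-trivial element of $\Gamma$ moves every point outside $\bigcup\operatorname{int}B_\xi$ by at least $\epsilon_0$.

\subsection{Reducing to modular curves}

Let $\mathbb{A}_f$ be the finite adeles of $k$, and let $\Gamma^1$ be the preimage of $\Gamma$ in $\SL(2,k)$. Since $\Gamma$ is a congruence group,
$$\Gamma^1=\SL(2,k)\cap K_\Gamma$$
for a compact open subgroup $K_\Gamma<\SL(2,\mathbb{A}_f)$. Fix a Haar measure $\mu$; it is invariant under conjugation by $\GL(2,k)$. As $\SL(2,k)$ is dense in $\SL(2,\mathbb{A}_f)$, the covolume of $\Gamma^1$ is $c_k/\mu(K_\Gamma)$, where $c_k$ depends only on $k$.

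We use strong approximation in the following form \cite{We}, \cite[Theorem 5.4]{No}: a finitely generated subgroup of $\SL(2,O_d)$ which is Zariski dense in $\mathrm{Res}_{k/\Q}\SL_2$ has open closure in $\SL(2,\mathbb{A}_f)$.

\begin{lemma}\label{planar}
Fix $C>0$. For all but finitely many congruence manifolds $\H^3/\Gamma$ the following holds. If $\gamma_1,\gamma_2,\gamma_3\in\Gamma$ move a common point by at most $C$ and generate a non-elementary group $H$, then $H$ preserves a plane.
\end{lemma}

\begin{proof}
Lift the $\gamma_i$ to $\SL(2,\C)$. The traces of $\gamma_i$, $\gamma_i\gamma_j$ and $\gamma_1\gamma_2\gamma_3$ are bounded in terms of $C$, and their squares lie in $O_d$. They therefore lie in a finite set depending only on $C$. These traces determine the irreducible triple up to conjugacy, so $H$ belongs to one of finitely many conjugacy classes. It suffices to fix a class which preserves no plane, and to bound the covolume of the congruence groups containing a member of it.

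Let $H^1<\SL(2,k)$ be the preimage of the subgroup generated by the squares in $H$. This subgroup is normal of finite index in $H$, and a non-elementary group preserves at most one plane, so $H^1$ preserves no plane. Its traces are therefore not all real, and so the class of $H$ determines $k$.

The identity component of the real Zariski closure of $H^1$ in $\SL(2,\C)$ is not solvable, not compact, and not conjugate to $\SL(2,\R)$. Thus $H^1$ is Zariski dense in $\mathrm{Res}_{k/\Q}\SL_2$. Strong approximation, applied to the finite index subgroup $H^1\cap\SL(2,O_d)$, shows that the closure $K_H\subset K_\Gamma$ of $H^1$ is open. By the Skolem--Noether theorem, conjugate copies of $H$ in $\PGL(2,k)$ give $\GL(2,k)$-conjugate groups $H^1$. So $\mu(K_H)$ depends only on the class of $H$, and $\vol(\H^3/\Gamma)\le c_k/\mu(K_H)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Write $e_{12}(x)$ and $e_{21}(x)$ for the elementary matrices. After conjugating in $\GL(2,k)$, we have $u=e_{12}(1)$ and $v=e_{21}(q)$ with $q\in O_d$. Both move the point at height $1$ above $0$ by an amount bounded in terms of $Q$. By Lemma~\ref{planar} they preserve a plane $\Pi$. It must be the plane over $\R$, so $q\in\Z$.

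The closed group $K_\Gamma$ contains $e_{12}(\widehat\Z)$ and $e_{21}(q\widehat\Z)$. We claim that each element of $\Gamma_1(|q|)$ is a product of such matrices. It is enough to check this over each $\Z_p$, with a number of factors independent of $p$. For $p\nmid q$ it is row reduction. For $p\mid q$, write the top left entry as $x=1+qt$. Then
$$\begin{pmatrix}x&y\\z&*\end{pmatrix}=e_{21}(z/x)\begin{pmatrix}x&0\\0&x^{-1}\end{pmatrix}e_{12}(y/x),$$
and the same identity applied to $e_{12}(t)e_{21}(q)$ expresses the diagonal factor in the required form. Hence $\Gamma_1(|q|)<\Gamma^1$. Since $\Gamma$ is torsion-free, $|q|\ge4$. This proves (1).

At each cusp $\xi$ of $\Gamma_1(|q|)$, the horoball $B_\xi$ contains the horodisc on whose boundary a primitive parabolic of $\Gamma_1(|q|)$ has length $1$. So $\Pi^0$ projects into a compact subset of $Y_1(|q|)$ depending only on $q$. Consequently there is $R_0=R_0(Q)$ such that
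\begin{equation}\label{pair}
\text{each $y\in\Pi^0$ is moved at most $R_0$ by some $\Gamma_1(|q|)$-conjugate of the pair $(u,v)$.}
\end{equation}
If $\gamma$ moves $y$ by at most $R$, then by Lemma~\ref{planar} this pair and $\gamma$ preserve a common plane, which can only be $\Pi$. This proves (2).
\end{proof}

\subsection{Grouping the cusps}

Fix a number $D$, larger than various absolute constants. Put
$$Q=e^D,\qquad T=3D,\qquad R=4T+R_0(Q)+1,$$
and assume from now on that $M$ satisfies Theorem~\ref{main2} for these values. Let $\cP$ be the set of planes $\Pi$ that it provides. ``Horoball'' will mean one of the $B_\xi$.

The signed distance between $B_\xi$ and $B_\eta$ is $\log|q(u_\xi,u_\eta)|$. So distinct horoballs are at least $\log4$ apart, and if they are less than $D$ apart, then their centres lie on the boundary of a plane of $\cP$.

\begin{lemma}\label{separate}
Let $\Pi,\Pi'$ be distinct planes of $\cP$, and let $y\in\Pi^0$.
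\begin{enumerate}
\item If $d(y,B_\xi)\le T$, then $u_\xi$ preserves $\Pi$, and so $\xi\in\partial\Pi$.
\item $d(y,\Pi')>T$.
\item If $d(\Pi,B_\xi)<D$, then $\xi\in\partial\Pi$.
\item $\Pi\cap\Pi'=\emptyset$. If $d(\Pi,\Pi')<D$, then some horoball meets both planes.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $u_\xi$ moves $y$ by at most $2T+1\le R$. It follows that any horoball meeting $\Pi$ is centred on $\partial\Pi$, since its boundary meets $\Pi^0$. In particular, a point of $\Pi$ at depth $t$ in a horoball is within $t$ of $\Pi^0$.

For (2), a point of $\Pi'$ within $T$ of $y$ has depth at most $T$ in any horoball. So some point of $(\Pi')^0$ is within $2T$ of $y$. The pair given by \eqref{pair} at that point moves $y$ by at most $4T+R_0$. It therefore preserves $\Pi$ as well as $\Pi'$, which is impossible.

For (3), take a point of $\Pi$ within $D$ of $B_\xi$. Either it lies in $B_\xi$, or it has depth at most $D$ in every horoball. In the second case some point of $\Pi^0$ is within $2D$ of $B_\xi$, and (1) applies.

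For (4), a point of $\Pi$ within $D$ of $\Pi'$ lies in some $B_\xi$, by (2). By (3) and (1), both planes are $u_\xi$-invariant. With $\xi=\infty$ they are then parallel vertical planes.
\end{proof}

A {\em cluster} is a component of the union of the horoballs and the planes of $\cP$. By the above, distinct clusters are at least $D$ apart. The {\em incidence graph} of a cluster has a vertex for each of its planes and horoballs, with an edge when a plane meets a horoball.

\begin{lemma}\label{tree}
The incidence graph of a cluster is a tree. There is an absolute constant $\delta$ such that the closed convex hull of each cluster lies within $\delta$ of the cluster.
\end{lemma}

\begin{proof}
Consider a path $B_0,\Pi_1,B_1,\dots,\Pi_n,B_n$ without backtracking. The geodesic joining the centres of $B_{i-1}$ and $B_i$ lies in $\Pi_i$. Let $\alpha_i$ be its segment between the two horoballs, and let $\beta_i\subset B_i$ be the geodesic from the end of $\alpha_i$ to the start of $\alpha_{i+1}$.

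By Lemma~\ref{separate}(2), $\beta_i$ is longer than $T$, so it is nearly perpendicular to $\partial B_i$ at both ends. The $\alpha_i$ are exactly perpendicular. So every subpath of $\alpha_1\beta_1\alpha_2\cdots\alpha_n$ of length at most $T$ has at most two corners, with angles close to $\pi$. As $T$ is large, the local-to-global principle shows that the whole path is a quasi-geodesic with absolute constants.

A cycle in the incidence graph would give a bounded quasi-geodesic of infinite length, so there is none. Any two points of a cluster are joined inside it by a path as above, together with at most four more geodesic segments. So the geodesic between them stays within an absolute distance of the cluster. Finally, every point of the convex hull lies in a tetrahedron with vertices in the cluster, and hence within an absolute distance of one of its edges.
\end{proof}

For each cluster $\Lambda$ choose, equivariantly, a closed convex set $C(\Lambda)$ with smooth boundary which contains $\Lambda$ in its interior and lies within $\delta+2$ of $\Lambda$. To obtain it, note that $\sinh$ of the distance to the convex hull is strictly convex off the hull. Smooth this function in $M$ by \cite{GW}, and take a sublevel set.

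Let $r$ be the absolute constant of Proposition~\ref{cat} below, and put $a=r+\delta+2$. Let $\Omega\subset M$ be the complement of the images of the open $r$-neighbourhoods of the sets $C(\Lambda)$. It is a compact manifold, possibly disconnected. The principal curvatures of its boundary $S$ lie in $[\tanh r,\coth r]$. Let $\Omega_\rho$ be the set of points of $\Omega$ at distance at least $\rho$ from $S$.

\begin{lemma}\label{bulk}
\leavevmode
\begin{enumerate}
\item If $\Pi\in\cP$ and $y\in\Pi^0$, then both points at distance $a+2$ from $y$ along the normal to $\Pi$ project into $\Omega$.
\item $\area(S)\le\vol(M)/(D/2-a)$.
\item $\vol(M\setminus\Omega_\rho)\le C_\rho\area(S)$, where $C_\rho$ depends only on $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points in (1) are at distance at least $\log\cosh(a+2)>a$ from the horoballs centred on $\partial\Pi$. By Lemma~\ref{separate}, they are at distance at least $T-a-2>a$ from all other horoballs and planes. For (2), the collar of $S$ of width $D/2-a$ in $\Omega$ is embedded, and the normal flow expands area by convexity.

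For (3), we first show that every $x\in\H^3$ outside the horoballs is within an absolute distance of the preimage of $\Omega$. If $x$ is within $2a+4$ of a plane $\Pi\in\cP$, then it is within $4a+8$ of $\Pi^0$, and (1) applies. Otherwise, we may assume that $x$ is within $a+1$ of some $B_\xi$. Move it directly away from $\xi$ to a point $x'$ at distance $a+1$ from $B_\xi$. Then $x'$ is more than $a+3$ from every plane of $\cP$.

Suppose that another horoball $B_\eta$ were within $a+1$ of $x'$. Then the geodesic from $\xi$ to $\eta$ would lie in a plane of $\cP$. Normalize so that $\xi=\infty$, $\eta=0$ and $\partial B_\xi$ has height $1$. The point $x'$ has height $e^{-a-1}$ and lies in a horoball at $0$ of diameter at most $e^{a+1}$. So its horizontal coordinate has modulus at most $1$, and it is within $a+2$ of the geodesic. This is a contradiction, so $x'$ projects into $\Omega$.

Thus the part of $M\setminus\Omega_\rho$ outside the cusps lies within a distance of $S$ bounded in terms of $\rho$. Since $S$ has bounded principal curvatures, its volume is bounded by a multiple of $\area(S)$. This part contains disjoint outer collars of width $1/2$ of all the cusps, and the volume of a cusp is an absolute multiple of that of its collar.
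\end{proof}

\subsection{Coning off the clusters}\label{cone}

Let $X$ be $\Omega$ with a single cone attached along $S$.

\begin{proposition}\label{cat}
If $r$ is a sufficiently large absolute constant, then the metric on $\Omega$ extends to a locally $\CAT(-1/5)$ metric on $X$, which is Riemannian away from the cone point. The same holds for each component of $\Omega$.
\end{proposition}

\begin{proof}
Let $m$ be the induced metric on $S$ and $K$ its curvature. Write the shape operator, for the normal pointing into $\Omega$, as $1+E$. Both $E$ and $K=\det(1+E)-1$ tend to $0$ uniformly as $r\to\infty$. Consider metrics
$$dt^2+m(A_t\,\cdot\,,A_t\,\cdot\,),\qquad A_t=f(t)+\psi(t)E.$$
The hyperbolic metric near $S$ is given by $f=e^t$ and $\psi=\sinh t$, with $t\ge0$ in $\Omega$.

Each $A_t$ satisfies the Codazzi equation. So the level surfaces have Levi-Civita connection $A_t^{-1}\nabla A_t$ and curvature $K/\det A_t$. Their shape operators $A_t^{-1}A_t'$ again satisfy the Codazzi equation, so the mixed terms of the curvature tensor vanish. The eigenvalues of the curvature operator are therefore
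\begin{equation}\label{curv}
\text{the two eigenvalues of }-A_t^{-1}A_t'',\qquad\text{and}\qquad\frac{K-\det A_t'}{\det A_t}.
\end{equation}

Fix a smooth function $\psi$ equal to $\sinh t$ near $0$ and to $0$ for $t\le-1$. Fix a smooth function $\varphi$ with values in $[1/4,1]$, equal to $1$ for $t\ge-1$ and to $1/4$ for $t\le-1.1$. Let $f$ solve $f''=\varphi f$, with $f=e^t$ for $t\ge-1$. The equation $(f'/f)'=\varphi-(f'/f)^2$ shows that $f'/f\ge1$ as $t$ decreases, until $f$ vanishes at some $t_0<-1.1$. On $[t_0,-1.1]$ we have $f=c_0\sinh((t-t_0)/2)$, and $f'\ge c_0/2$ on $[t_0,0]$. Use these functions to define the metric on the cone, for $t_0<t\le0$.

On $[-1,0]$, the quantities \eqref{curv} tend uniformly to $-1$ as $r\to\infty$. On $(t_0,-1]$ they equal $-\varphi$ and $(K-f'^2)/f^2$, which are at most $-1/4$ once $|K|\le c_0^2/16$.

Near $t_0$ the space is the cone of curvature $-1/4$ over $(S,c_0^2m/4)$. By \cite[II.3.14 and II.4.16]{BH}, it is $\CAT(-1/4)$ provided that this link has curvature at most $1$ and no closed geodesic shorter than $2\pi$. The curvature condition holds. It remains to show that the closed geodesics of $(S,m)$ are long when $r$ is large.

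Suppose first that the geodesic is non-trivial in $\Gamma$. Project a lift to $\partial C(\Lambda)$. This divides length by at least $\cosh r$, and the image lies outside the horoballs. So the geodesic has length at least $\epsilon_0\cosh r$. Otherwise, it lifts to a closed curve in $\H^3$ of curvature at most $\coth r$. If its farthest point from a given point on it is at distance $\ell$, then its curvature there is at least $\coth\ell$. So $\ell\ge r$, and its length is at least $2r$.
\end{proof}

By the Cartan--Hadamard theorem, the universal cover $\widetilde X$ is $\CAT(-1/5)$. If $\Omega$ embeds in a closed oriented $3$-manifold $N$, there is a map $\pi\colon N\to X$ which is the identity on $\Omega$ and sends the rest of $N$ to the cone. The class $\pi_*[N]$ has local degree $\pm1$ over the interior of $\Omega$, so it is non-zero. The same construction applies to a single component of $\Omega$. Since a map from $S^3$ to an aspherical space is null-homotopic, we obtain:

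\begin{lemma}\label{noembed}
No component of $\Omega$ embeds in $S^3$.\qed
\end{lemma}

\section{Genus and volume}

A simplex in $\widetilde X$ is {\em straight} if it is an iterated geodesic cone on its ordered vertices. Straight simplices are Lipschitz. Straightening lifts defines a chain map on the singular chains of $X$, which is chain homotopic to the identity.

\begin{lemma}\label{straight}
There are absolute constants $b_2,b_3$ bounding the area of a straight triangle and the volume of a straight tetrahedron, counted with multiplicity.
\end{lemma}

\begin{proof}
Rescale so that $\widetilde X$ is $\CAT(-1)$. Let $\phi$ be a Lipschitz simplex and $y$ a point. Put $\ell(p)=d(y,\phi(p))$, and let $\phi_t(p)$ be the point at distance $t$ from $y$ on the geodesic to $\phi(p)$. Comparison with the hyperbolic plane gives, almost everywhere,
$$|d\phi_t(w)|\le\frac{\sinh t}{\sinh\ell}\,\bigl(|d\phi(w)|^2-d\ell(w)^2\bigr)^{1/2}.$$
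Here $|d\phi(w)|$ is the metric derivative, which vanishes almost everywhere on the preimage of the cone points.

If $\phi$ is a unit speed geodesic, integrating in $t$ shows that the cone on $\phi$ has area at most $\int(1-\ell'^2)^{1/2}$. Comparison also gives $\ell''\ge1-\ell'^2$. So this integral is at most the total variation of $\arcsin\ell'$, which is at most $\pi$. If $\phi$ is a triangle, then the cone on $\phi$ has volume at most $\frac12\area(\phi)$, because $\int_0^\ell\sinh^2t\,dt\le\frac12\sinh^2\ell$.
\end{proof}

For a Lipschitz $3$-chain $z$ in $X$, let $\theta_z(x)$ be its local degree at $x$. This is defined for almost every $x\in\Omega$. By the area formula and Stokes' theorem, $\theta_z$ has bounded variation in the interior of $\Omega$, with
\begin{equation}\label{bv}
\int|\theta_z|\le\vol(z),\qquad\int|\nabla\theta_z|\le\area(\partial z).
\end{equation}
We use the same notation in $\widetilde X$.

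Now let $M$ embed in a closed orientable manifold $N$, and orient $N$ compatibly. If $z$ represents $\pi_*[N]$, then $\theta_z=1$ almost everywhere on $\Omega$.

\subsection{Proving the genus bound}

The first non-zero eigenvalue of the Laplacian of a congruence manifold is at least $3/4$ \cite{GJ}. Buser's inequality \cite{Bu} (see \cite{DM} for the non-compact case) then gives an absolute $h>0$ such that every subset of $M$ of volume $V\le\vol(M)/2$ has perimeter at least $hV$. By Lemma~\ref{bulk}, we can choose $D$ absolute so that
$$\area(S)\le\tfrac h8\vol(M),\qquad\vol(\Omega)\ge\tfrac12\vol(M).$$

Put $g=g(N)$. By Husz\'ar and Spreer \cite[Theorem 1]{HS}, $N$ has a triangulation whose tetrahedra can be ordered so that, for every $j$, at most $4g+2$ faces of the first $j$ tetrahedra are glued to later ones. Subdivide barycentrically, apply $\pi$, and straighten. The first $j$ tetrahedra give an integral chain $z_j$ in $X$, with the following properties:
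\begin{itemize}
\item $z_0=0$, and the last chain represents $\pi_*[N]$;
\item $z_{j+1}-z_j$ consists of at most $24$ straight tetrahedra;
\item $\partial z_j$ consists of at most $6(4g+2)$ straight triangles.
\end{itemize}

Let $E_j=\{x\in\Omega:\theta_{z_j}(x)\ge1\}$. These sets run from $\emptyset$ to $\Omega$. By \eqref{bv}, their volumes change by at most $24b_3$ at each step. So for some $j$,
$$\tfrac12\vol(\Omega)-24b_3\le\vol(E_j)\le\tfrac12\vol(\Omega).$$
By \eqref{bv} and the coarea formula, the perimeter of $E_j$ in $M$ is at most $6(4g+2)b_2+\area(S)$. Hence
$$h\bigl(\tfrac14\vol(M)-24b_3\bigr)\le6(4g+2)b_2+\tfrac h8\vol(M).$$
This gives the first inequality of Theorem~\ref{genus} when $\vol(M)$ is large.

\subsection{Proving the volume bound}

We improve $b_3$ to $v_3$, using a concentration argument in the style of P.-L.~Lions.

\begin{lemma}\label{sharp}
For every $\epsilon>0$ there is $\rho$, independent of $M$ and $D$, with the following property. If $Z\subset\widetilde X$ is the preimage of $\Omega_\rho$, then $\int_Z|\theta_\sigma|\le v_3+\epsilon$ for every straight tetrahedron $\sigma$.
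\end{lemma}

\begin{proof}
Suppose that this fails for a sequence $\widetilde X_n,Z_n,\sigma_n$ with $\rho_n\to\infty$. Let $y_0^n,\dots,y_3^n$ be the vertices of $\sigma_n$, and put $\theta_n=\theta_{\sigma_n}$. We pass to subsequences freely.

{\em Limits.} Let $x_n\in Z_n$. The ball $B(x_n,\rho_n)$ is isometric to a hyperbolic ball, which we centre at a fixed point of $\H^3$. If $y_i^n$ is outside this ball, replace it by the point where the geodesic $[x_n,y_i^n]$ leaves the ball. The resulting points converge to the vertices $y_i\in\H^3\cup\partial\H^3$ of a possibly degenerate tetrahedron $\sigma$. We claim that $|\theta_n|$ converges in $L^1_{\rm loc}$ to the indicator function of $\sigma$. By \eqref{bv} and compactness in $BV$, it suffices to prove convergence at each point $x$ not on a face of $\sigma$.

By comparison, a geodesic segment which avoids $B(x,\rho_n/2)$ subtends an angle $o(1)$ at $x$. So the directions from $x$ to the $y_i^n$ converge to the directions to the $y_i$. A segment inside this ball projects to a great arc in the sphere of directions at $x$. Hence any segment whose ends subtend an angle bounded away from $\pi$ projects to within $o(1)$ of the great arc joining the directions of its ends.

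Any three of the limiting directions lie in an open hemisphere. It follows that each edge and face of $\sigma_n$ projects to within $o(1)$ of the spherical convex hull of the directions of its vertices. So for large $n$ the projection of $\partial\sigma_n$ has the same degree as that of $\partial\sigma$. This degree is $\theta_n(x)$, which proves the claim.

{\em Concentration.} Let $B$ be a unit ball centred in $Z_n$, and put $m_B=\int_B|\theta_n|$. Since $\theta_n$ is integer-valued, the Sobolev inequality gives
$$m_B^{2/3}\le\|\theta_n\|_{L^{3/2}(B)}\le C\int_B(|\theta_n|+|\nabla\theta_n|).$$
Cover a subset $Y\subset Z_n$ by unit balls centred in $Y$, with bounded overlap. Summing, and using Lemma~\ref{straight}, we get $\int_Y|\theta_n|\le C'\sup_Bm_B^{1/3}$. So if $\int_Y|\theta_n|\ge\epsilon/2$, then some unit ball centred in $Y$ has $m_B\ge m_0(\epsilon)>0$.

{\em Conclusion.} Applying this to $Y=Z_n$ gives points $x_n$ at which the limit tetrahedron has positive volume. That volume is at most $v_3$. So we can choose $s_n\to\infty$ with $\int_{B(x_n,s_n)}|\theta_n|\le v_3+\epsilon/2$. Applying it again to $Z_n\setminus B(x_n,s_n)$ gives points $x_n'$, with $d(x_n,x_n')\to\infty$, at which the limit also has positive volume.

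The limit vertices at $x_n$ are distinct, so the Gromov products $(y_i^n|y_j^n)_{x_n}$ are bounded for $i\ne j$. By hyperbolicity, $(y_i^n|x_n')_{x_n}$ is bounded for at least three values of $i$. For these,
$$(y_i^n|x_n)_{x_n'}=d(x_n,x_n')-(y_i^n|x_n')_{x_n}\to\infty.$$
So three of the limit vertices at $x_n'$ coincide, which is a contradiction.
\end{proof}

Given $\epsilon$, take $\rho$ from Lemma~\ref{sharp}. By Lemma~\ref{bulk}, we can choose $D$ so that $\vol(\Omega_\rho)\ge(1-\epsilon)\vol(M)$. Let $\sum a_i\sigma_i$ be a real fundamental cycle of $N$. Apply $\pi$, straighten, and integrate the local degree over $\Omega_\rho$. This gives
$$(1-\epsilon)\vol(M)\le(v_3+\epsilon)\sum|a_i|.$$
Since $\epsilon$ is arbitrary, Theorem~\ref{genus} follows.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) is immediate. If $M$ is a link complement in $N$, then $N$ is a Dehn filling of $M$. So $v_3\|N\|\le\vol(M)$ and $b_1(N)\le b_1(M)$. By Theorem~\ref{genus}, only finitely many $M$ can occur when $g(N)\le g$ or $\|N\|=0$. This bounds the volume in the first case and the Betti number in the second.
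\end{proof}

\section{The exceptional cases}\label{exceptional}

Fix an absolute $D$ which is large enough for \S\ref{prelim} and satisfies $e^D\ge40$ and $\epsilon_0\sinh(D/2-\delta)>2\pi$. By Theorem~\ref{main2} and Lemma~\ref{separate}, the planes of $\cP$ project to an embedded totally geodesic surface $F\subset M$ of finite area. It may be empty, disconnected or one-sided.

Let $U$ be a thin regular neighbourhood of the union of $F$ and the images of the horoballs. Let $W$ be the closure of $M\setminus U$. The components of the preimage of $U$ correspond to the clusters. For a Dehn filling $N$ of $M$, write $N=W\cup U_N$. Let $F_N$ be the compact surface obtained by truncating $F$ and capping off those boundary curves which are meridians of $N$.

\subsection{Proving a filling is hyperbolic}

\begin{lemma}\label{long}
The boundary of $W$ is $\pi_1$-injective in $M$. Let $P\subset W$ be a connected, orientable, properly embedded, incompressible and boundary-incompressible surface, with $n\ge1$ boundary curves, all essential in $\partial W$. Then $-\chi(P)>n$.
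\end{lemma}

\begin{proof}
A lift of a component of $\partial W$ is a union of simply connected pieces: copies of the sets $\Pi^0$, and strips or whole horospheres. By Lemma~\ref{tree}, they are glued along lines in the pattern of a tree. So the lift is simply connected. This proves the first statement, and shows that each component $\widetilde W$ of the preimage of $W$ is simply connected.

By the Loop Theorem, applied in $W$ and in its double, $P$ is $\pi_1$-injective and no essential arc of $P$ is homotopic into $\partial W$ relative to its ends. Lift the universal cover $\widetilde P$ to $\widetilde W$. Since $\H^3$ is simply connected, $\widetilde W$ meets the neighbourhood of a given cluster in at most one boundary component. Therefore distinct boundary lines of $\widetilde P$ lie on distinct clusters.

Let $\gamma$ generate the stabilizer of a boundary line lying on the cluster $\Lambda$. Then $\gamma$ preserves the convex hull of $\Lambda$. If $\gamma$ is loxodromic, its axis lies in the hull. If it is parabolic with fixed point $\xi$, then the hull contains a ray to $\xi$, so $B_\xi\subset\Lambda$. Distinct hulls are at least $D-2\delta$ apart. Hence distinct boundary lines give elements with no common fixed point. In particular $P$ is not an annulus, and so $\chi(P)<0$.

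Choose an ideal triangulation of the interior of $P$, spun around the loxodromic boundary curves. By the previous paragraph its edges straighten to geodesics. We obtain a pleated surface $P'\to M$ \cite[\S8.8]{Th}. Here $P'$ is hyperbolic of area $-2\pi\chi(P)$, and the map is $1$-Lipschitz. Each loxodromic boundary curve becomes a geodesic boundary of length at least $\epsilon_0$, and each parabolic one becomes a cusp.

In the universal cover of $P'$, consider the boundary geodesics, and the horodiscs on whose boundaries the peripheral elements have length $1$. The geodesics map to axes. A horodisc maps into the corresponding $B_\xi$, since the map does not increase displacement. So these sets map into the hulls of distinct clusters, and they are pairwise at least $D-2\delta$ apart. Their $(D/2-\delta)$-neighbourhoods project to $n$ disjoint regions of $P'$. Each has area at least $\epsilon_0\sinh(D/2-\delta)>2\pi$.
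\end{proof}

\begin{proposition}\label{hyp}
For all but finitely many $M$, the following holds. If every component of $F_N$ has negative Euler characteristic, then $N$ is hyperbolic.
\end{proposition}

\begin{proof}
We first examine $U_N$. It is built from an $I$-bundle over $F_N$, together with the following pieces. A filling solid torus in which the curves of $F$ are meridians contributes the caps of $F_N$ and some $1$-handles. The other filling solid tori, and the unfilled cusps, are either components of $U_N$ or are attached along $\pi_1$-injective vertical annuli. All the pieces are irreducible, so $U_N$ is irreducible.

An incompressible torus in $U_N$ can be isotoped off the $1$-handles, so as to meet the vertical annuli minimally, in essential curves. Since each component of $F_N$ has negative Euler characteristic, an incompressible annulus in the $I$-bundle with boundary on the vertical annuli is parallel into one of them. So the torus misses these annuli. It then lies in an unfilled cusp and is peripheral.

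Suppose now that $N$ contains an essential sphere, or is irreducible and contains a non-peripheral incompressible torus. Let $\Sigma$ be such a surface, transverse to $\partial W$. It cannot lie in $U_N$, by the above. Nor can it lie in $W$, because $M$ is irreducible and its incompressible tori are parallel to cusps. Put $P=\Sigma\cap W$, and let $\chi_-(P)$ be the sum of $\max(0,-\chi)$ over its components. Choose $\Sigma$ to minimize $(\chi_-(P),|\partial P|)$ lexicographically.

If a curve of $\partial P$ were inessential in $\partial W$, surgery along an innermost disc would reduce $|\partial P|$ without increasing $\chi_-$. So all the curves are essential, and $P$ has no disc components. Surgery along a compressing disc for $P$ would reduce $\chi_-$. In each of these surgeries we retain an essential sphere or an isotopic torus. Isotopy across a boundary-compressing disc would either reduce $\chi_-$, or turn an annulus into a disc and reduce $|\partial P|$.

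Thus Lemma~\ref{long} applies to every component of $P$. The surface $\Sigma\cap U_N$ has at most $|\partial P|$ disc components, so
$$0\le\chi(\Sigma)\le\chi(P)+|\partial P|<0,$$
a contradiction.

By geometrization, $N$ is hyperbolic or Seifert fibred. In the second case, filling any remaining cusps gives a closed manifold which contains $M$ and has simplicial volume zero. This contradicts Theorem~\ref{genus}.
\end{proof}

So in an exceptional filling, some component of $F_N$ has non-negative Euler characteristic. Capping off its remaining boundary gives a sphere, projective plane, torus or Klein bottle. This proves that (1) implies (2) in Theorem~\ref{main}, together with the statement about meridional punctures.

\subsection{Proving a filling is not hyperbolic}

Let $G\subset M$ be a surface as in Theorem~\ref{main}(2), with $n$ punctures. Its area is at most $2\pi n$. Consider the horodiscs in its universal cover on whose boundaries the primitive parabolics have length $6.3>2\pi$. If they were disjoint, they would give $G$ area at least $6.3\,n$. So two of them meet, and the corresponding parabolics satisfy
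$$0<|q|\le6.3^2<40.$$
By Theorem~\ref{main2}, $G$ is a component of $F$ and is covered by $Y_1(|q|)$, with $4\le|q|\le39$.

Since $G$ is embedded, its curves on any one cusp torus are parallel. Fill the cusps meeting $G$ along these slopes, and fill the others arbitrarily. In the resulting closed manifold $N$, the surface $G$ caps off to a closed surface $\widehat G$ with $\chi(\widehat G)\ge0$. Let $\Sigma=\widehat G$ if this is two-sided, and otherwise let $\Sigma$ be the boundary of its regular neighbourhood. Then $\Sigma$ is a sphere or torus disjoint from $\Omega$.

Suppose that $N$ is hyperbolic. Then $\Sigma$ bounds a ball or a solid torus, or lies in a ball. In each case $\Sigma$ separates $N$, and one of its sides embeds in $S^3$. This side is not a neighbourhood of a closed non-orientable surface. So, by Lemma~\ref{bulk}(1), it contains a component of $\Omega$. This contradicts Lemma~\ref{noembed}. Hence (2) implies (1).

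\subsection{The final assertion}

It remains to give infinitely many examples. Fix $d$, and take $q\in\{4,5,\dots,12,14,15\}$, so that $Y_1(q)$ has genus at most one. For multiples $n$ of $q$, let
$$\Gamma_n=\Gamma_1(q)\cdot\Gamma(nO_d)<\PSL(2,O_d).$$
Every element of $\Gamma_n$ has a lift with trace congruent to $2$ modulo $q$. An elliptic element would have trace $0$ or $\pm1$, so $\Gamma_n$ is torsion-free. The image of $\Gamma_n$ modulo $n$ lies in that of $\SL(2,\Z)$, so its index tends to infinity.

For large $n$, the plane over $\R$ belongs to $\cP$. It therefore projects to an embedded surface covered by $Y_1(q)$. By the Riemann--Hurwitz formula, this surface has non-negative Euler characteristic once its punctures are filled in. So $\H^3/\Gamma_n$ satisfies (2), and hence (1). This completes the proof of Theorem~\ref{main}.\qed

\end{document}
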